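# Exactly $n$ or infinitely many closed Reeb orbits on dynamically convex spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a non-degenerate dynamically convex Reeb flow on $S^{2n-1}$ has exactly $n$ or infinitely many prime closed orbits, for every $n$. This was known for $n\le3$ and for centrally symmetric flows. Without non-degeneracy, we show that a dynamically convex flow with finitely many prime orbits has the same homologically visible orbits as an irrational ellipsoid. The new tool is a deformation of the chain-level Batalin–Vilkovisky structure on filtered symplectic homology.

## 1. Introduction

Let $W\subset\mathbb R^{2n}$, $n\ge2$, be a compact star-shaped domain with smooth boundary. The Reeb flows on such boundaries are the Reeb flows on the standard contact sphere. The *$n$-or-$\infty$ conjecture* says that each of them has exactly $n$ or infinitely many prime closed orbits. It is the basic case of the question that motivates Abreu and Macarini [AM]. The lower bound is the multiplicity conjecture. The upper bound is the contact Hofer–Zehnder conjecture.

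Write $\mu$ for the Conley–Zehnder index (its lower semicontinuous extension for degenerate orbits) and $\hat\mu$ for the mean index. The flow is *dynamically convex* if $\mu\ge n+1$ for all closed orbits. This holds when $\partial W$ is convex with positive curvature.

A non-degenerate prime orbit is *alternating* if its return map has an odd number of eigenvalues in $(-1,0)$. Its even iterates are then *bad*, and all other non-degenerate orbits are *good*. An isolated closed orbit is *visible* if its local symplectic homology over $\mathbb Q$ is non-zero. A non-degenerate orbit is visible exactly when it is good.

### Previous results

* For $n=2$ the conjecture is a theorem [HWZ, CGHHL].
* The lower bound $n$ was proved for non-degenerate convex and dynamically convex flows in [LZ, GK], and under weaker index conditions in [DLLW, FZ]. Çineli, Ginzburg and Gürel [CGG1] proved it for all dynamically convex flows. With no index condition, only two orbits were known for non-degenerate flows; see [CGG3, §1.1].
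* The upper bound was proved for non-degenerate *lacunary* flows, where all indices have the same parity, by Gürel [Gü]. Abreu and Macarini [AM] extended this to prequantization bundles.
* A non-degenerate dynamically convex flow with finitely many prime orbits has exactly $n$ non-alternating ones, and no others if $W=-W$ [CGG1].
* The best general upper bound for such flows is $2n-3$ for $n\ge3$ [CGG3], which settles $n=3$. The same paper shows that, for every $n>3$, the known index and action constraints have formal solutions with an extra alternating orbit. So those constraints cannot prove the conjecture.

### New results

**Theorem A.** *A non-degenerate dynamically convex Reeb flow on $S^{2n-1}$ has exactly $n$ or infinitely many prime closed orbits.*

This follows from a rigidity theorem that allows degenerate orbits.

**Theorem B.** *Suppose that the flow on $\partial W$ is dynamically convex and has finitely many prime closed orbits. Then there are closed orbits $x_1,\dots,x_n$, whose periods $a_1,\dots,a_n$ have pairwise irrational ratios, such that the visible closed orbits are exactly the iterates $x_j^k$, $k\ge1$.*

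*In particular, exactly $n$ prime orbits have a visible iterate, and the graded barcode of the rational symplectic homology of $W$ is that of the ellipsoid $E(a_1,\dots,a_n)$.*

Theorem B is a contact counterpart of Shelukhin's theorem [Sh], which also counts only homologically visible orbits. Our last theorem goes beyond dynamical convexity.

**Theorem C.** *Consider a non-degenerate Reeb flow on the standard $S^{2n-1}$.*

*(a) Suppose that some integer $j\ge n$ with $j\equiv n \pmod 2$ is not the index of a good orbit; for instance, no orbit has index $n$. Then there are exactly $n$ or infinitely many prime closed orbits.*

*(b) If $n\ge3$, there are at least three prime closed orbits, with no index assumption. In particular, the multiplicity conjecture holds for all non-degenerate flows on $S^5$.*

We do not exclude invisible degenerate orbits, and the full conjecture without index assumptions remains open.

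### Idea of the proof

For an ellipsoid, filtered symplectic homology has a torus-equivariant refinement. Crossing a period multiplies the generator by a weight of the torus. The existence of the product then forces divisibility relations between products of weights, as in abelian Coulomb branches [BFN].

A general flow has no torus action. However, at times when all closed orbits nearly close up, there are classes that behave like Seidel elements (§4). We deform the chain-level algebra along two of them, in the manner of Barannikov and Kontsevich [BK]. This produces the weights and the divisibility (§5). Unique factorization then separates orbits with incommensurable periods, and the counting function of each commensurability class must be superadditive. An alternating orbit violates this.

## 2. Input from Floer theory

For $t>0$ not a period, let $V_t$ be the integral symplectic homology of $W$ below action $t$. Equivalently, it is the Floer homology of a Hamiltonian of slope $t$. We grade it by the Conley–Zehnder index minus $n$, and write $V_t(\mathbb F)$ for other coefficients. We use the following standard structure.

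* The continuation maps $\iota:V_t\to V_{t'}$ fit in exact triangles with groups $V_{t,t'}$. If $[t,t']$ contains no period, then $V_{t,t'}=0$. If it contains just one period $w$, then $V_{t,t'}$ is the direct sum of the local homologies $SH(z)$ of the orbits $z$ of period $w$.
* The pair-of-pants product $V_s\otimes V_t\to V_{s+t}$ has degree $0$ and commutes with $\iota$. For small $\varepsilon$ we have $V_\varepsilon=\mathbb Z\cdot1$, and multiplication by $1$ is $\iota$.
* The Batalin–Vilkovisky (BV) operator $\Delta$ has degree $1$ and acts on the exact triangles.

We also use three known results.

**(F1)** ([CGG1, Theorems C and E, Corollary D, §4.1.1]; see also [CGG3, §2.2].) Under the hypotheses of Theorem B:

1. $\dim V_t(\mathbb F)=1$ for every field $\mathbb F$.
2. The visible orbits have distinct periods. The $i$-th in order of period has rational equivariant local homology $\mathbb Q$, in Conley–Zehnder degree $n-1+2i$. This degree differs from its mean index by at most $n-1$.
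3. $V_t(\mathbb Q)$ lies in degree $2i$ when exactly $i$ visible orbits have period below $t$.
4. At least $n$ prime orbits have a visible iterate.

**(F2)** (Shelukhin–Zhao [SZ, main theorem], after Seidel [Se].) Let $p$ be an odd prime, and let $\phi$ be the time-one map of a Hamiltonian of slope $t$, where $pt$ is not a period. Over $\mathbb F_p$, the $p$-fold product has an equivariant refinement
$$\mathcal P:H^*(\mathbb Z/p;CF^*(\phi)^{\otimes p})\to HF^*_{\mathbb Z/p}(\phi^p).$$
It becomes an isomorphism after inverting the generator $u\in H^2(B\mathbb Z/p)$. After this localization, $e\mapsto e^{\otimes p}$ identifies the source with $HF^*(\phi)\otimes\mathbb F_p((u))\langle\theta\rangle$, where $\theta$ is an exterior generator of degree $1$. Here the cohomological degree is minus our degree.

**(F3)** ([BO2], [Z].) Floer complexes carry operators $\delta_i$ of degree $2i-1$ with $(\sum u^i\delta_i)^2=0$, where $\delta_0$ is the differential and $\delta_1$ induces $\Delta$. The local complex of a non-degenerate orbit $z$ of multiplicity $m$ has generators $\check z,\hat z$ of degrees $\mu(z)-n$ and $\mu(z)-n+1$.

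* If $z$ is good, then $\delta_0=0$ and $\delta_1\check z=\pm m\hat z$.
* If $z$ is bad, then $\delta_0\hat z=\pm2\check z$ and $\delta_1=0$.

### A strict model

A *dg BV algebra* is a graded commutative dg algebra $(A,\partial)$, not necessarily unital, with an operator $\Delta$ of degree $1$. We require that $\Delta^2=\partial\Delta+\Delta\partial=0$ and that
$$\{a,b\}=\Delta(ab)-(\Delta a)b-(-1)^{|a|}a\Delta b$$
is a derivation in each variable. This bracket satisfies the graded Jacobi identity.

**Proposition 1.** *There is a dg BV algebra $A$ over $\mathbb R$ with an increasing filtration by subcomplexes $A_t$ such that $A_sA_t\subset A_{s+t}$ and $\Delta A_t\subset A_t$. For non-periods $0<t<t'$,*
$$H(A_t)=V_t(\mathbb R),\qquad H(A_{t'}/A_t)=V_{t,t'}(\mathbb R).$$
*These identifications respect the exact triangles, the operator $\Delta$, and the product on the groups $V_t$.*

*Proof.* We apply the construction of Abouzaid, Groman and Varolgunes to $W\subset\mathbb R^{2n}$; see [AGV, Theorems 1.4, 1.8, 1.9], and Remark 1.5 there for Liouville manifolds. It gives a complete torsion-free complex over the Novikov ring, with an action of the operad $P$ of chains on the moduli spaces of framed genus zero curves. The complex is a completed bar construction on Hamiltonian Floer complexes, and the action extends the Floer-theoretic operations. The natural map from the completed telescope of a cofinal sequence of Hamiltonians is a quasi-isomorphism. Everything is $\mathbb Z$-graded because $c_1=0$.

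Let $q$ be the Novikov variable. Each Floer solution is counted with $q$ raised to its topological energy. By exactness, this energy is the total action of the inputs minus the action of the output. Give $q^a$ weight $a$, give each orbit weight equal to its action, and give chains of curves and of Floer data weight $0$. Then the differential, the $P$-action and the comparison map are homogeneous.

Let $A'_t$ be the part of weight $t$. It is a direct summand as a complex of real vector spaces. Multiplication by $q^{t'-t}$ embeds $A'_t$ in $A'_{t'}$, so the union $A'$ is a filtered $P$-algebra. The weight $t$ part of the telescope is its subcomplex of action at most $t$. Hence $A'$ has the required homology groups and operations.

The operad $P$ is formal, and its homology is the operad $BV$ [GiS, Šev]; see [AGV, §1.4]. Choose quasi-isomorphisms of operads $P\leftarrow Q\to BV$ inducing this identification. Let $A$ be the two-sided bar construction $B(BV,Q,A')$, with the tensor product filtration. It is a filtered dg BV algebra, and there are filtered maps of $Q$-algebras
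$$A'\leftarrow B(Q,Q,A')\to A.$$
Both are quasi-isomorphisms at every filtration level. For the first, the standard contraction preserves the filtration. For the second, $Q(k)\otimes_{S_k}Y\to BV(k)\otimes_{S_k}Y$ is a quasi-isomorphism for every complex $Y$ of real $S_k$-modules. ∎

## 3. Walls and their multiplicities

In §§3–6 we assume the hypotheses of Theorem B. A *wall* is the period of a visible orbit. Let $D(t)$ be the number of walls in $(0,t]$. By (F1) and universal coefficients,
$$V_t=\mathbb Z e_t,\qquad \deg e_t=2D(t).$$
We take $e_t=1$ for small $t$.

Divide the prime orbits into classes $c=1,\dots,r$ according to commensurability of periods. Choose $g_c>0$ so that all periods in class $c$ lie in $g_c\mathbb N$. Put $\Sigma=\bigsqcup_c g_c\mathbb N$. Then $D=\sum_cD_c$, where $D_c$ counts the walls in $g_c\mathbb N$.

For $w\in\Sigma$, choose $t^-<w<t^+$ with $[t^-,t^+]\cap\Sigma=\{w\}$. We define an integer $m_w$, which is independent of the choices up to sign.

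* If $w$ is not a wall, put $\iota e_{t^-}=m_we_{t^+}$.
* If $w$ is a wall, then $\iota=0$ for degree reasons. Thus $V_{t^-,t^+}=\mathbb Zy\oplus\mathbb Z\bar e_{t^+}$, where the connecting map sends $y$ to $e_{t^-}$ and $\bar e_{t^+}$ is the image of $e_{t^+}$. Put $\Delta y=m_w\bar e_{t^+}$.

**Lemma 2.** *There is an integer $N\ge1$ with the following properties.*

*(a) For each $c$, whether $kg_c$ is a wall depends only on $\gcd(k,N)$.*

*(b) All $m_w$ are non-zero. Let $w=kg_c$ and let $p\nmid N$ be prime. If $p\nmid k$, then $p\nmid m_w$. If $p\mid k$ and $w$ is a wall, then $p\mid m_w$.*

*(c) If $z$ is visible with period $w$, $p$ is any prime, and $pw$ is a wall, then $z^p$ is visible.*

*Proof.* For a finitely generated complex $C$ as in (F3), consider the $2$-periodic homology of $(C[u,u^{-1}],\sum u^i\delta_i)$. When these groups are finite, put $h(C)=|H_0|/|H_1|$. This number is invariant under equivalences and multiplicative over finite filtrations. The homology is computed by a spectral sequence with first page $H(C)[u^{\pm1}]$ and first differential $u\Delta$.

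Let $x$ be a prime orbit with return map $\varphi$. Write the fixed point index of $\varphi^k$ as $\sum_{d\mid k}d\,b_d$. By [CMY], the $b_d$ are integers and only finitely many are non-zero.

Fix $k$ and perturb the contact form so that $x^k$ splits into non-degenerate orbits $z$. Put
$$\epsilon(z)=(-1)^{\mu(z)-n+1},\qquad \chi(x^k)=\sum_{z\text{ good}}\epsilon(z).$$
The sign $\epsilon(z)$ is the fixed point index of $z$. The number $\chi(x^k)$ is the normalized Euler characteristic of the equivariant local homology. By (F1), it equals $1$ if $x^k$ is visible and $0$ otherwise.

Each $z$ has the form $\gamma^{k/d}$, where $\gamma$ is a prime orbit of the perturbed flow winding $d$ times along $x$. Among the coefficients indexed by divisors of $k$, the orbit $\gamma$ contributes $\epsilon(\gamma)$ to $b_d$. If $z$ is bad, it also contributes $-\epsilon(\gamma)$ to $b_{2d}$. By (F3), the local complex of $z$ has $h=(k/d)^{\epsilon(\gamma)}$ if $z$ is good, and $h=2^{\epsilon(\gamma)}$ if $z$ is bad. Filtering by action gives
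$$\chi(x^k)=\sum_{d\mid k}b_d,\qquad h(x^k)=\prod_{d\mid k}(k/d)^{b_d}.$$
The first formula, applied to the finitely many prime orbits, proves (a). Together the two formulas give, for every prime $p$,
$$\operatorname{ord}_p h(x^k)=\sum_{i\ge1,\ p^i\mid k}\chi(x^{k/p^i}).\tag{1}$$

In the same way, $h$ is defined for the complex computing $V_{t^-,t^+}$, and equals the product of the $h(z)$ over the orbits of period $w$. The spectral sequence shows, in both cases of the definition of $m_w$, that $m_w\neq0$ and that this number is $|m_w|$. Summing (1), we get
$$\operatorname{ord}_pm_w=\#\{i\ge1: w/p^i\text{ is a wall}\}.$$
With (a), this proves (b).

For (c), suppose that $z^p$ is invisible. Then $SH(z^p)$ is finite. It is also a summand of the free group $V_{t^-,t^+}$ at the wall $pw$, so it vanishes. Thus $h(z^p)=1$. But (1) gives $\operatorname{ord}_ph(z^p)\ge\chi(z)=1$. ∎

## 4. Return classes

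Call $s$ a *$\delta$-return with vector* $\kappa\in\mathbb N^r$ if
$$0<s-N\kappa_cg_c<\delta\quad\text{for all }c.$$

**Lemma 3.** *There are $\lambda,\lambda'\in\mathbb Z^r$ such that all the integers*
$$\lambda_c,\qquad\lambda'_c,\qquad\lambda_c\lambda'_{c'}-\lambda_{c'}\lambda'_c\quad(c\ne c')\tag{2}$$
*are non-zero and the following holds. For every prime $p$ and every $\delta>0$, each of $\lambda,\lambda'$ is congruent mod $p$ to the vector of a $\delta$-return.*

*Proof.* Let $U\subset\mathbb R^r$ be the smallest rational subspace containing $\omega=(1/(Ng_c))_c$, and let $\Lambda=U\cap\mathbb Z^r$. The coordinate functions on $U$ are non-zero. No two are proportional, since the constant of proportionality would be rational and the $g_c$ are incommensurable. So the product of the expressions (2) is a non-zero polynomial on $U\times U$. Choose $(\lambda,\lambda')\in\Lambda^2$ where it does not vanish.

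By Kronecker's theorem, every tail of the ray $\mathbb R_+\omega$ is dense in $U/p\Lambda$. Hence there are arbitrarily large $T$, and $\kappa\in\lambda+p\Lambda$, with $|T-N\kappa_cg_c|<\delta/2$ for all $c$. Take $s=T+\delta/2$. The same argument applies to $\lambda'$. ∎

A *ladder* is a finite set $G\subset(0,\infty)\setminus\Sigma$ with $\min G<\min\Sigma$ and with at most one point of $\Sigma$ between consecutive elements. A prime $p$ is *large for $G$* if it is odd, $p\nmid N$, and $pg_c>\max G$ for all $c$. A $\delta$-return $s$ is *$(G,p)$-adapted* if $[t,t+p\delta]\cap\Sigma=\emptyset$ for all $t\in G$.

Let $s$ be adapted and $1\le j\le p$. In class $c$, translation by $js$ is a translation by a multiple of $Ng_c$ followed by a positive translation by less than $p\delta$. Lemma 2(a) therefore gives the following.

* For $t\in G\cup\{0\}$ we have $t+js\notin\Sigma$ and $D(t+js)=D(t)+jD(s)$. The interval $[js,js+\min G]$ misses $\Sigma$.
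* Let $t^-<t^+$ be consecutive in $G$. If $[t^-,t^+]$ misses $\Sigma$, so does its translate by $js$. If it contains $w=kg_c$, then its translate meets $\Sigma$ only in
$$w_j=(k+jN\kappa_c)g_c,$$
and $w_j$ is a wall exactly when $w$ is.

Put $\sigma=e_s$. For $t\in G$, define integers $\rho_j(t)$ by $\sigma^je_t=\rho_j(t)e_{t+js}$.

**Lemma 4.** *Let $p$ be large for $G$, and let $s$ be $(G,p)$-adapted with vector $\kappa$.*

*(a) We have $p\nmid\rho_j(t)$ for all $t\in G$ and $1\le j\le p$.*

*(b) Let $w=kg_c$ be a wall between consecutive elements $t^\pm$ of $G$, and let $y$ be as in §3. Then*
$$\{\sigma,y\}=\beta_w\,\sigma\Delta y\quad\text{in }H(A_{t^++s}/A_{t^-+s})$$
*for a $p$-integral rational number $\beta_w$. If $p\nmid\kappa_c$, then $\beta_w\equiv N\kappa_c/k\pmod p$.*

*Proof.* (a) Since $\rho_j(t)$ divides $\rho_p(t)$, it suffices to treat $j=p$.

We first show that $\sigma^p\ne0$ mod $p$. By (F2), $\mathcal P(\sigma^{\otimes p})\neq0$. This class has cohomological degree $-2pD(s)=-2D(ps)$, the only degree in which $HF^*(\phi^p)$ is non-zero. Since $u$ and $\theta$ have positive degree, the forgetful map $HF^*_{\mathbb Z/p}(\phi^p)\to HF^*(\phi^p)$ is injective in this degree. It sends $\mathcal P(\sigma^{\otimes p})$ to $\sigma^p$, so $\sigma^p\neq0$ mod $p$. This proves (a) for $t=\min G$.

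Now let $t^-<t^+$ be consecutive in $G$, and assume that $p\nmid\rho_p(t^-)$. If no point of $\Sigma$ lies between them, then $\rho_p(t^+)=\pm\rho_p(t^-)$. Otherwise let $w=kg_c$ be that point. As $0<k<p$, Lemma 2(b) shows that $m_w$ and $m_{w_p}$ are prime to $p$. It is therefore enough to prove
$$m_{w_p}\rho_p(t^-)\equiv m_w\rho_p(t^+)\pmod p.\tag{3}$$

If $w$ is not a wall, then (3) is an equality, because $\iota$ commutes with multiplication by $\sigma^p$.

Suppose that $w$ is a wall. Let $y_j$ be the odd generator of $V_{t^-+js,\,t^++js}$. We compute in the homology of the quotients of $A$. The connecting map shows that $\sigma^jy=\rho_j(t^-)y_j$. Also $\Delta(\sigma^j)=0$, since $V_{js}$ lies in even degree. The BV relation gives
$$\Delta(\sigma^jy)=\sigma^j\Delta y+j\sigma^{j-1}\{\sigma,y\}.$$
The case $j=1$ shows that $\{\sigma,y\}=\nu\,\bar e_{t^++s}$ for an integer $\nu$. The general case then reads
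$$m_{w_j}\rho_j(t^-)\,e_{t^++js}=m_w\rho_j(t^+)\,e_{t^++js}+j\nu\,\sigma^{j-1}e_{t^++s}.\tag{4}$$
All its terms lie in the free group $V_{t^++js}$, so (4) holds over $\mathbb Z$. Taking $j=p$ gives (3).

(b) The number $\beta_w=\nu/(m_w\rho_1(t^+))$ satisfies the stated identity and is $p$-integral by (a). Equation (4) becomes
$$m_{w_j}\rho_j(t^-)=(1+j\beta_w)\,m_w\rho_j(t^+).$$
If $p\nmid\kappa_c$, choose $1\le j<p$ with $p\mid k+jN\kappa_c$. Then $p\mid m_{w_j}$ by Lemma 2(b). Hence $\beta_w\equiv-1/j\equiv N\kappa_c/k \pmod p$. ∎

## 5. Superadditivity in each class

**Theorem 5.** *For every class $c$ and all $t_1,t_2>0$,*
$$D_c(t_1)+D_c(t_2)\le D_c(t_1+t_2).$$

*Proof.* By right-continuity we may assume that $t_1,t_2,t_1+t_2\notin\Sigma$. Put $E=D(t_1+t_2)$; we may assume $E\ge1$. Choose $\varepsilon<\min(t_1,t_2)$ with $2\varepsilon<\min\Sigma$. Choose a ladder $G$ with maximum $t_1+t_2$ that contains $\varepsilon,2\varepsilon,t_1,t_2$.

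**Step 1: two return classes.** Make the following choices in order.

1. A prime $p>E$, large for $G$, dividing none of the integers (2).
2. A $(G,p)$-adapted return $s_1$ with vector $\equiv\lambda \pmod p$.
3. A ladder $G'$ containing all positive numbers $t+js_1$ with $t\in G\cup\{0\}$ and $0\le j\le E$.
4. A prime $p'>p$, large for $G'$.
5. A $(G',p')$-adapted return $s_2$ with vector $\equiv\lambda'\pmod p$.

Then $s_2$ is also $(G,p)$-adapted. Put $\sigma_i=e_{s_i}$. We use multi-indices $\alpha=(\alpha_1,\alpha_2)$ and write $\alpha\cdot s=\alpha_1s_1+\alpha_2s_2$.

For $|\alpha|\le E$ and $t\in G\cup\{0\}$, the number $t+\alpha\cdot s$ is not in $\Sigma$. Apply Lemma 4(a) first to $(G,p,s_1)$ and then to $(G',p',s_2)$. This gives
$$\sigma^\alpha e_t\ne0\quad\text{in }V_{t+\alpha\cdot s}(\mathbb R)\qquad(t\in G,\ |\alpha|\le E).\tag{5}$$

For each wall $w=kg_c<t_1+t_2$, apply Lemma 4(b) to $(G,p,s_1)$ and to $(G,p,s_2)$. We obtain rational numbers with
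$$(\beta_{w,1},\beta_{w,2})\equiv\tfrac Nk(\lambda_c,\lambda'_c)\pmod p.$$
Define the linear form
$$\ell_w=\beta_{w,1}\zeta_1+\beta_{w,2}\zeta_2\in S:=\mathbb R[\zeta_1,\zeta_2].$$
Since $p$ divides none of the integers (2):

$(*)$ *Each $\ell_w$ is non-zero, and forms belonging to different classes are not proportional.*

**Step 2: the deformation.** Let $z_i$ be a variable of degree $-2D(s_i)-2$. Work in the dg BV algebra $A\otimes\mathbb R[z_1,z_2]/(z_1,z_2)^{E+1}$. Put
$$\mathfrak g=\bigoplus_{1\le|\alpha|\le E}z^\alpha A_{\alpha\cdot s},\qquad \tilde A_t=\bigoplus_{|\alpha|\le E}z^\alpha A_{t+\alpha\cdot s}.$$
Products and brackets with elements of $\mathfrak g$ preserve $\mathfrak g$ and each $\tilde A_t$. Also $\tilde A_t\tilde A_{t'}\subset\tilde A_{t+t'}$.

Choose cycles $\tau_i\in A_{s_i}$ representing $\sigma_i$. There is an element $\tau=z_1\tau_1+z_2\tau_2+\cdots\in\mathfrak g$ of degree $-2$ with
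$$\partial\tau+\tfrac12\{\tau,\tau\}=0.\tag{6}$$
Indeed, suppose that (6) holds below order $l$ in $z$. By the Jacobi identity, each coefficient of order $l$ on the left is a cycle of odd degree in the corresponding $A_{\alpha\cdot s}$. That complex has no odd homology, so we can correct $\tau$ in order $l$.

By (6), $d=\partial+\{\tau,\cdot\}$ is a differential. It is a derivation of the product and preserves each $\tilde A_t$. Put $\tilde V_t=H(\tilde A_t,d)$.

Applying $z_i\,\partial/\partial z_i$ to (6) shows that $z_i\,\partial\tau/\partial z_i\in\mathfrak g$ is a $d$-cycle of degree $-2$. Let $\zeta_i$ act on $\tilde V_t$ by multiplication by this cycle. Then each $\tilde V_t$ is a graded module over $S_E=S/(\zeta_1,\zeta_2)^{E+1}$. The maps $\iota$ induced by inclusion are $S_E$-linear, and the products are $S_E$-bilinear.

**Step 3: freeness.** For $t\in G$, filter $\tilde A_t$ by the order in $z$. The first page of the spectral sequence is
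$$\bigoplus_{|\alpha|\le E}z^\alpha V_{t+\alpha\cdot s}(\mathbb R).$$
It lies in even degrees, so it is the associated graded space of $\tilde V_t$.

Choose $\tilde e_t\in\tilde V_t$ of degree $2D(t)$ with leading term $e_t$. The class $\zeta^\alpha\tilde e_t$ has leading term $z^\alpha\sigma^\alpha e_t$. By (5), these leading terms form a basis of the first page. Thus *$\tilde V_t$ is a free $S_E$-module of rank one, generated by $\tilde e_t$.*

**Step 4: continuation maps.** Let $t^-<t^+$ be consecutive in $G$. If no wall lies between them, then $\iota\tilde e_{t^-}$ is a real multiple of $\tilde e_{t^+}$ for degree reasons. Its leading term shows that the multiple is non-zero.

If a wall $w$ lies between them, then for degree reasons
$$\iota\tilde e_{t^-}=(l_1\zeta_1+l_2\zeta_2)\,\tilde e_{t^+}\qquad\text{with }l_i\in\mathbb R.$$
Represent $\tilde e_{t^-}$ by $f_0+z_1f_1+z_2f_2+\cdots$, where $f_0\in A_{t^-}$ and $f_i\in A_{t^-+s_i}$. Write $f_0=\partial Y$ with $Y\in A_{t^+}$. Then $Y$ represents the relative class $y$.

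Subtracting $dY$, we see that $\iota\tilde e_{t^-}$ is represented by
$$\sum_iz_i\bigl(f_i-\{\tau_i,Y\}\bigr)+\text{terms of higher order}.$$
Hence $[f_i-\{\tau_i,Y\}]=l_i\sigma_ie_{t^+}$ in $H(A_{t^++s_i})$. Passing to the quotient by $A_{t^-+s_i}$ removes $f_i$, and gives
$$l_i\,\sigma_i\bar e_{t^+}=-\{\sigma_i,y\}=-\beta_{w,i}m_w\,\sigma_i\bar e_{t^+}.$$
Since $\sigma_i\bar e_{t^+}\ne0$, we conclude that
$$\iota\tilde e_{t^-}=-m_w\,\ell_w\,\tilde e_{t^+}.$$

**Step 5: divisibility.** Put $L_t=\prod_{w<t}\ell_w$, the product over walls. By Step 4, the image of $\tilde e_\varepsilon$ in $\tilde V_{t_i}$ is a non-zero real multiple of $L_{t_i}\tilde e_{t_i}$. Likewise, the image of $\tilde e_{2\varepsilon}$ in $\tilde V_{t_1+t_2}$ is a non-zero real multiple of $L_{t_1+t_2}\tilde e_{t_1+t_2}$.

By Step 3, $\tilde e_\varepsilon^2=\tilde e_{2\varepsilon}$, and $\tilde e_{t_1}\tilde e_{t_2}=R\,\tilde e_{t_1+t_2}$ for some $R\in S$. Products commute with $\iota$. Therefore
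$$L_{t_1}L_{t_2}R=\mathrm{const}\cdot L_{t_1+t_2}\quad\text{in }S_E,$$
with a non-zero constant. The polynomial $L_{t_1+t_2}$ is non-zero and homogeneous of degree $E$. Comparing the parts of degree $E$ gives
$$L_{t_1}L_{t_2}\ \text{ divides }\ L_{t_1+t_2}\quad\text{in }\mathbb R[\zeta_1,\zeta_2].$$

Now count, with multiplicity, the linear factors proportional to some $\ell_w$ with $w$ in class $c$. By $(*)$, the polynomial $L_t$ has exactly $D_c(t)$ of them. Unique factorization gives the theorem. ∎

## 6. Proofs of Theorems A and B

**The walls of a class form an arithmetic progression.** Consider a class that has walls, and rescale so that $g_c=1$. Put $M=D_c(N)$ and $\vartheta=M/N$. By Lemma 2(a), $D_c(t+N)=D_c(t)+M$, and $M\ge1$.

Theorem 5 gives $D_c(t)\le D_c(jt)/j$ for all $j$. Letting $j\to\infty$, we get $D_c(t)\le\vartheta t$.

By Lemma 2(a), the walls in $(0,N)$ are symmetric under $k\mapsto N-k$. So for non-integer $t\in(0,N)$ we have $D_c(t)+D_c(N-t)\ge M-1$. Hence
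$$\vartheta t\ \ge\ D_c(t)\ \ge\ M-1-\vartheta(N-t)=\vartheta t-1.$$
By periodicity and right-continuity, $D_c(t)=\lfloor\vartheta t\rfloor$ for all $t>0$.

The set of all walls is therefore $a_1\mathbb N\sqcup\dots\sqcup a_m\mathbb N$ for some $m$, where the $a_j$ have pairwise irrational ratios.

**The visible orbits.** Let $x_j$ be the visible orbit of period $a_j$. By Lemma 2(c) and induction on the number of prime factors of $k$, every $x_j^k$ is visible. Visible orbits have distinct periods, so there are no others. By (F1), $m\ge n$.

**The bound $m\le n$.** A visible orbit $z$ of period $w$ has degree $n-1+2\sum_j\lfloor w/a_j\rfloor$. Apply this to $z^k$ and let $k\to\infty$ to get $\hat\mu(z)=2w\sum_j1/a_j$. The degree is at least $\hat\mu(z)-(n-1)$, so
$$\sum_{j=1}^m\operatorname{frac}(w/a_j)\le n-1.$$
By Dirichlet's theorem, there are positive integers $k_j$ for which the distinct numbers $k_ja_j$ are arbitrarily close together. Let $w$ be the smallest of them. Then $m-1$ of the fractional parts are arbitrarily close to $1$, so $m\le n$.

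Thus $m=n$, and $V_t(\mathbb Q)$ is one-dimensional in degree $2\sum_j\lfloor t/a_j\rfloor$, as for the ellipsoid. This proves Theorem B. Every non-degenerate prime orbit is visible, so Theorem A follows. ∎

## 7. Proof of Theorem C

Now assume only that the flow is non-degenerate and has finitely many prime orbits $x_i$, with periods $a_i$. Let $c_j$ be the number of good closed orbits of index $j$. We refine the Smith-theoretic argument of [CGG1] by keeping track of $\Delta$.

**Lemma 6.** *If $p$ is an odd prime and $pt$ is not a period, then*
$$\dim V_t(\mathbb F_p)\le\dim H\bigl(V_{pt}(\mathbb F_p),\Delta\bigr).$$

*Proof.* The target of $\mathcal P$ in (F2) is the Borel construction for the subgroup $\mathbb Z/p\subset S^1$ of loop rotations. By continuation, it can be computed from any $\mathbb Z/p$-invariant family of Floer data of slope $pt$ over $S^\infty$. Take an $S^1$-invariant family.

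The resulting family over $B\mathbb Z/p$ is pulled back from $BS^1$ along a circle bundle with Euler class $pu$. The Gysin sequence of this bundle, constructed as in [BO1], reads
$$\cdots\to HF_{S^1}^{*-2}\xrightarrow{\ pu\ }HF^*_{S^1}\to HF^*_{\mathbb Z/p}\to HF_{S^1}^{*-1}\to\cdots .$$
Over $\mathbb F_p$ the first map vanishes. By (F2), $u^{-1}HF^*_{S^1}$ therefore has dimension $\dim V_t(\mathbb F_p)$ over $\mathbb F_p((u))$. Its $u$-adic spectral sequence has second page $H(V_{pt}(\mathbb F_p),\Delta)((u))$, which gives the inequality. ∎

**Proposition 7.** *All mean indices are positive. Moreover, $c_j\le c_{j+2}$ for all $j$, with equality when $j\ge n$.*

Negative mean indices were excluded earlier in [CGG2].

*Proof.* Over every field, the bars in the barcode of $V_t$ have length at most a constant $C$ independent of the field ([GS]; see [CGG3, §2.2]). Fix a large $L$ and an integer $l_0>(L+1)/\min a_i$.

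**Choice of a window.** Call $T$ an *$\eta$-recurrence* if there are even integers $k_i$ such that $|T-k_ia_i|<\eta$, and the $k_i$-th power of each unit eigenvalue of the return map of $x_i$ is within $\eta$ of $1$. For small $\eta$, the index iteration formula [CGG3, §2.1] gives integers $d_i$ with
$$\mu(x_i^{k_i+l})=d_i+\mu(x_i^l)\qquad(1\le l\le l_0).\tag{7}$$
Each $d_i$ is within $1/4$ of both $\hat\mu(x_i^{k_i})$ and $T\hat\mu(x_i)/a_i$.

Take an $\eta/2$-recurrence $T_0$ whose integers $k_i^0$ exceed $l_0$, and a prime $p>2\max k_i^0$. By almost periodicity of linear flows on tori, the $\eta/2$-recurrences with all $k_i$ divisible by $2p$ meet every sufficiently long interval. Adding $T_0$, we see that every sufficiently long interval contains an $\eta$-recurrence $T$ with $p\nmid k_i+l$ for all $i$ and all $|l|\le l_0$.

The function $\dim V_t(\mathbb F_p)$ is bounded, because the bars have bounded length and the periods have bounded density. It attains its maximum on an interval $I$. By Lemma 6, it is also maximal on $p^eI$ for every $e\ge1$, and $\Delta=0$ there. So we can choose $T$ as above, arbitrarily large, with $\Delta=0$ on $V_t(\mathbb F_p)$ throughout the window $|t-T|\le L$.

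**Successors.** Let $w$ be a period inside the window, and take $t^\pm$ close to $w$. By (F3), $V_{t^-,t^+}(\mathbb F_p)$ has basis $\check z,\hat z$, where $z$ runs over the good orbits of period $w$. Their multiplicities are prime to $p$, so $\ker\Delta=\operatorname{im}\Delta=\operatorname{span}\{\hat z\}$.

Since $\Delta$ vanishes on $V_{t^\pm}(\mathbb F_p)$, exactness shows that the image of $V_{t^+}(\mathbb F_p)$ contains $\operatorname{im}\Delta$ and lies in $\ker\Delta$. It therefore equals $\operatorname{span}\{\hat z\}$. Thus each good orbit $z$ ends one bar of Conley–Zehnder degree $\mu(z)-1$ and starts one of degree $\mu(z)+1$.

Fix such a matching of orbits with ends of bars. Each good orbit at distance more than $C$ from the ends of the window then has a *successor*. This is a good orbit whose index is larger by $2$ and whose period is larger by at most $C$. It also has a *predecessor*, and the two operations are mutually inverse.

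For large $T$, an orbit and its successor have the same ratio of mean index to period, since there are only finitely many such ratios and $|\mu-\hat\mu|\le n-1$. Hence they have the same $d_i$. Taking $n$ successors raises the index by $2n$, and so raises the mean index. It also raises the period. Every prime orbit has a good iterate near $T$, so all mean indices are positive. In particular each $c_j$ is finite.

**Counting.** Given $j$, take $L$ so large that all orbits of index $j$ or $j+2$ have period less than $L-C-1$. Define the *relative index* of $x_i^{k_i+l}$ to be its index minus $d_i$. By (7), $c_j$ and $c_{j+2}$ count the good orbits in the window with $l\ge1$ and relative index $j$ and $j+2$ respectively.

Taking successors increases the period and so preserves the condition $l\ge1$. Thus $c_j\le c_{j+2}$. Orbits with $l\le0$ have relative index less than $n$. Hence, for $j\ge n$, taking predecessors gives the reverse inequality. ∎

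The rational positive equivariant symplectic homology of $W$ is $\mathbb Q$ in degrees $n+1,n+3,\dots$ and zero otherwise. It is the homology of a complex generated by the good orbits [GG].

**Proof of (a).** By Proposition 7, $c_j=0$ for all $j\equiv n\pmod2$. The differential of this complex then vanishes, so every prime orbit has index at least $n+1$. Since $\mu(x^{k+1})\ge\mu(x^k)+\mu(x)-(n-1)$, the flow is dynamically convex. Theorem A applies. ∎

**Proof of (b).** Suppose that there are at most two prime orbits. Then $c_n>0$ by (a), and $c_{n+1}>0$ because the homology in that degree is non-zero. Good iterates have the same index parity as their prime orbit. So there are exactly two prime orbits, of opposite parities.

Let $x$ be either of them, and write $\hat\mu=\hat\mu(x)$. For $j\ge n$ of the corresponding parity, $c_j$ is a positive constant that counts good iterates of $x$. Comparing densities shows that $\hat\mu$ is rational. We claim that $\mu(x^k)=k\hat\mu$ whenever $x^k$ is good.

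The iteration formula reads
$$\mu(x^k)=k\hat\mu+F(k\theta),\qquad F(\xi)=\sum_i\bigl(1-2\operatorname{frac}\xi_i\bigr).$$
Here $\theta$ is a point of a torus, its coordinates are irrational, and $\hat\mu-2\sum\theta_i\in\mathbb Z$. Choose an even $q$ such that $q\hat\mu\in2\mathbb Z$ and the closure of $\mathbb Zq\theta$ is connected.

Suppose that $x^{k_0}$ is good and $F(k_0\theta)\ne0$. Let $Y$ be the closure of $(k_0+q\mathbb N)\theta$. Each coordinate is uniformly distributed on $Y$, so $F$ has mean zero there. The sum $\sum\xi_i$ is constant on $Y$, so $F$ is locally constant away from the hypersurfaces $\xi_i=0$. Hence $F$ jumps across an open piece of one of them. Let $\xi$ be a generic point of this piece.

That hypersurface is a union of components of a closed subgroup. Any coordinate that is locally constant on it is therefore rational. It follows that no coordinate of $\xi+l\theta$ vanishes for $l\ne0$.

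Choose large $k,k'\equiv k_0\pmod q$ with $k\theta$ and $k'\theta$ very close to $\xi$, on opposite sides of the hypersurface. Put $J=(k'-k)\hat\mu\in2\mathbb Z$. Then
$$\mu(x^{k'+l})=\mu(x^{k+l})+J$$
holds for $0<|l|\le2n/\hat\mu$ and fails for $l=0$. Put $j=\mu(x^k)$. Only iterates with $|l|\le2n/\hat\mu$ can contribute to $c_j$ or $c_{j+J}$. Hence $c_{j+J}=c_j-1$, which contradicts Proposition 7. This proves the claim.

Distinct good iterates of $x$ thus have distinct indices, so $c_j=1$ for every $j\ge n$. The truncated Euler characteristics of the complex are then bounded, and they differ from those of its homology by at most $1$. But those of the homology are unbounded, a contradiction. ∎
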